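\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\def\g{\mathbf{g}}\def\D{\mathbf{D}}\def\R{\mathbf{R}}\def\W{\mathbf{W}}\def\PP{\mathbf{P}}\def\T{\mathbf{T}}
\def\LL{\mathcal{L}}\def\EE{\mathcal{E}}\def\GG{\mathcal{G}}\def\WW{\mathcal{W}}\def\YY{\mathcal{Y}}
\def\ep{\varepsilon}\def\ga{\gamma}\def\la{\lambda}\def\les{\lesssim}\def\pa{\partial}
\def\Sp{\mathbb{S}^2}\def\tr{\operatorname{tr}}\def\wg{\widehat{g}}
\def\sR{\mathsf{R}}\def\sW{\mathsf{W}}

\begin{document}
\title[The Einstein-Klein-Gordon system with minimal decay]{The Einstein-Klein-Gordon coupled system: global stability of the Minkowski solution under minimal decay}
\author{Claude}
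\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The Einstein-Klein-Gordon coupled system}
A Lorentzian metric $\g$ on a four-dimensional manifold $M$ and a massive scalar field $\psi$ evolve together according to
\begin{equation}\label{EKG}
\R_{\alpha\beta}=\D_\alpha\psi\D_\beta\psi+\tfrac12\psi^2\g_{\alpha\beta},\qquad \square_\g\psi=\psi .
\end{equation}
An initial data set on $\Sigma_0=\mathbb R^3$ consists of a Riemannian metric $\overline g$, a second fundamental form $k$, and the values $\psi_0,\psi_1$ of $\psi$ and its normal derivative. They are subject to the constraints
\begin{equation}\label{constr}
\overline D_n\tr k-\overline D^jk_{jn}=\psi_1\overline D_n\psi_0,\qquad \overline R+(\tr k)^2-|k|^2=\psi_1^2+|\overline D\psi_0|^2+\psi_0^2 .
\end{equation}
Every smooth data set has a unique maximal globally hyperbolic development \cite{CG}.

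Ionescu and Pausader \cite{IP} proved that the Minkowski solution is stable when $\overline g$ approaches the Euclidean metric $e$ almost as fast as $|x|^{-1}$. LeFloch and Ma \cite{LM2} reached rates faster than $|x|^{-1/2}$. We show that any rate $|x|^{-\ga}$ with $\ga>0$ is enough.

\subsection{The global stability theorem}

\begin{theorem}\label{Main}
Let $\ga\in(0,1/2]$ and $\delta\in(0,\ga/10]$. There is $\overline\ep=\overline\ep(\ga,\delta)>0$ with the following property. Assume that $(\overline g,k,\psi_0,\psi_1)$ is smooth, satisfies \eqref{constr}, and
\begin{equation}\label{small}
\begin{split}
\sum_{j\le7}\|\langle x\rangle^{\min(j,4)-\frac32+\ga}\pa^j(\overline g-e)\|_{L^2}&+\sum_{j\le6}\|\langle x\rangle^{\min(j,3)-\frac12+\ga}\pa^jk\|_{L^2}\\
&+\|\langle x\rangle^{\frac52+\ga}\psi_0\|_{H^7}+\|\langle x\rangle^{\frac52+\ga}\psi_1\|_{H^6}\le\ep_0\le\overline\ep .
\end{split}
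\end{equation}
Let $(M,\g,\psi)$ be the maximal globally hyperbolic development and let $O$ be the origin of $\Sigma_0$.

(i) The spacetime is causally geodesically complete, and $\exp_O:T_OM\to M$ is a diffeomorphism.

(ii) Let $(t,x^1,x^2,x^3)$ be normal coordinates at $O$ with $\pa_t$ normal to $\Sigma_0$ at $O$, and let $r$ be the spatial radius. In the region $t\ge0$, $t^2-r^2\le1$, with the norm defined in subsection \ref{norms},
\[
|\R|\les\ep_0\langle t-r\rangle^{-1}\langle t+r\rangle^{-1-\ga+\delta},\qquad |\psi|+|\D\psi|\les\ep_0\langle t-r\rangle^{-1/2}\langle t+r\rangle^{-3/2+\delta}.
\]

(iii) In the region $t>0$, $\tau:=\sqrt{t^2-r^2}\ge1$, we have $\g=-d\tau^2+\tau^2\wg(\tau)$, where $\wg(\tau)$ is within $O(\ep_0)$ of the hyperbolic metric on $\mathbb H^3$. In orthonormal frames containing $\pa_\tau$,
\[
|\tau\pa_\tau\wg|+\|\tau^2\R\|_{H^1_{ul}}\les\ep_0\tau^{-\ga+\delta},\qquad|\psi|+|\D\psi|\les\ep_0\tau^{-3/2+\delta}.
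\]
Here $H^1_{ul}$ is the supremum of the $H^1$ norms on unit balls. The same statements hold for $t\le0$.
\end{theorem}

\subsubsection{Global stability results in General Relativity}
In vacuum, the stability of Minkowski space is due to Christodoulou and Klainerman \cite{CK}, with a later proof in wave coordinates by Lindblad and Rodnianski \cite{LR}. The required decay was lowered to $\ga=1/2$ by Bieri \cite{Bi} and to every $\ga>0$ by Shen \cite{Sh1}. Luk, Oh and Warnick \cite{LOW} gave another proof for $\ga>0$, and Shen \cite{Sh2} recently reached $\ga=0$. Slowly decaying vacuum data are constructed in \cite{SW}.

For the system \eqref{EKG}, data that are Schwarzschild outside a compact set were treated by LeFloch and Ma \cite{LM1} and by Q.~Wang \cite{Wa}. General data were treated in \cite{IP}, with about $200$ derivatives, and in \cite{LM2}, with $\ga>1/2$ and about $20$ weighted derivatives. We know of no earlier result with a massive field and $\ga\le1/2$.

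\subsubsection{Initial-data assumptions}
The smallness hypothesis of the main theorem of \cite{IP} implies \eqref{small} for every $\ga\le1/2$. For the scalar field this is immediate, since \cite{IP} assumes $\langle x\rangle^3(\langle\nabla\rangle\psi_0,\psi_1)\in H^{10}$. For the metric, let $F$ be $|\nabla|^a(\overline g-e)$ or $|\nabla|^{a-1}k$, where $a$ is slightly larger than $1/2$. Their hypothesis bounds $\langle\xi\rangle^{10}|\xi|^j\pa_\xi^j\widehat F$ in $L^2$ for $j\le3$. The functions $\pa^4\overline g$ and $\pa^3k$ are obtained from $F$ by multipliers of degree $4-a>3$. Hence $\langle x\rangle^3(\pa^4\overline g,\pa^3k)$ is small in $H^6$, and Hardy's inequality bounds the lower derivatives. Only the hypotheses are being compared here: we do not construct the global wave coordinates or the scattering profiles of \cite{IP}.

The range $\ga>0$ is sharp up to the endpoint, by a scaling argument taken from \cite{Sh2}. Li and Yu \cite{LY} constructed smooth vacuum data on $\mathbb R^3$, trivial near the origin and Kerr near infinity, whose development contains a trapped surface. By Penrose's theorem this development is null incomplete. The same is true for the rescaled data $\overline g(x/\la)$, $\la^{-1}k(x/\la)$. If $\ga<0$, their norm \eqref{small} is $O(\la^\ga)$, which tends to $0$ as $\la\to\infty$.

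We do not settle the endpoint $\ga=0$, which is known in vacuum. Our argument loses small powers and integrates the curvature along rays, and both steps need $\ga>0$. We also do not expect the weight $5/2+\ga$ on the scalar field to be optimal.

\subsection{Main ideas}
We use one gauge in the whole spacetime, namely normal coordinates at $O$. The frame and the connection are then explicit radial integrals of the curvature.

Outside the hyperboloid $\tau=1$ these integrals do not decay. They are, however, small when measured in a frame boosted by $\sqrt{\langle t+r\rangle/\langle t-r\rangle}$ and at the length scale $\sqrt{\langle t+r\rangle\langle t-r\rangle}$. In that frame every error term is absorbed by a weighted energy inequality, and no null condition has to be checked. We propagate decay for two derivatives of the curvature and allow the third to grow. This is what lets us include the data of \cite{IP}.

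Inside the hyperboloid the lapse equals $1$. The scalar field therefore oscillates with the exact phase $\tau$, and no long-range correction appears, however slowly the metric decays. The curvature on a hyperboloid need not be square integrable. We use exponential weights centered at an arbitrary point of $\mathbb H^3$ and take the supremum over the center.

Several ingredients come from earlier work. The Bel--Robinson energy is that of \cite{CK}, and our multipliers are of the $r^p$ type of \cite{DR}, as in \cite{Sh1}. The boosted frame is essentially the edge-b frame of Hintz \cite{Hi}. A gauge normalized at the center, with non-decaying metric coefficients, appears in \cite{LOW}. Geodesic hyperboloids were used for \eqref{EKG} in \cite{Wa}. Our interior argument is closest to the work of Wang and Yuan \cite{WY} on the open Milne spacetime in Gaussian coordinates.

\subsection{Organization}
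Section \ref{setup} introduces the gauge and the exterior bootstrap proposition, which is proved in Sections \ref{energy} and \ref{frame}. Section \ref{interior} treats the interior region. Section \ref{final} completes the proof of Theorem \ref{Main}. Implicit constants may depend on $\ga$ and $\delta$, and $F*G$ denotes a sum of contractions with bounded coefficients. We set
\[
\eta:=\ga\delta/100,\qquad \ep_1:=\ep_0^{2/3}.
\]

\section{The main construction and preliminary estimates}\label{setup}

\subsection{Normal coordinates}
Identify $T_OM$ with Minkowski space $(\mathbb R^4,m)$. On a star-shaped set where $\exp_O$ is defined and nonsingular, pull back the solution and transport the standard basis in parallel along the rays. This gives an orthonormal frame $e_a=\pa_a+h_a^\mu\pa_\mu$, its coframe $\theta^a=dx^a+\vartheta^a_\mu dx^\mu$, and a connection form $\omega$.

Let $S=x^\mu\pa_\mu$. Then $\theta^a(S)=x^a$ and $\omega(S)=0$. The structure equations give $\LL_S\omega=\R(S,\cdot)$ and $\LL_S\theta^a=dx^a+\omega^a{}_bx^b$. With $Y_\mu:=\R(S,\pa_\mu)$, they integrate to the classical formulas
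\begin{equation}\label{radial}
\omega_\mu(x)=\int_0^1Y_\mu(\la x)\,d\la,\qquad \vartheta^a_\mu(x)=\int_0^1(1-\la)Y_\mu(\la x)^a{}_b\,x^b\,d\la .
\end{equation}
In particular $\vartheta$ and $h$ vanish when either index is contracted with $x$. Thus
\begin{equation}\label{gauss}
h_a^\mu\pa_\mu(t^2-r^2)=0 .
\end{equation}

We identify each spacetime tensor with its array of components in the frame $e_a$, and view this array as a tensor on Minkowski space. Then $\g$ becomes $m$, and
\begin{equation}\label{cov}
\D_a=\pa_a+h^\mu_a\pa_\mu+\omega(e_a)\cdot{} .
\end{equation}
The divergence theorem holds for $\D$ with the measure $\det\theta\,dx$.

Let $\phi=\D\psi$, and let $\W$ and $\PP$ be the Weyl and Schouten tensors. Then $\R=\W+\PP*m$ and
\begin{equation}\label{bianchi}
\D^a\W_{abcd}=\D_c\PP_{db}-\D_d\PP_{cb},\qquad \PP=\tfrac12\phi\otimes\phi+\tfrac1{12}(\psi^2-\phi^a\phi_a)m .
\end{equation}
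We write Klein-Gordon equations in the first order form
\begin{equation}\label{KG}
\D_a\varphi-\Phi_a=F^1_a,\qquad\D_a\Phi_b-\D_b\Phi_a=F^2_{ab},\qquad\D^a\Phi_a-\varphi=F^3 .
\end{equation}
The pair $(\psi,\phi)$ solves \eqref{KG} with $F=0$. The pair $(\phi_c,\D_a\phi_c)$ solves the covector-valued version with $F=\R*\phi$.

\subsection{The local theory}

\begin{lemma}\label{local}
The map $\exp_O$ is defined and nonsingular on $\{t=0\}$, and its image is a Cauchy hypersurface. For $R\ge1$, let $\|\cdot\|_{(R)}$ be the $L^2$ mean of the frame components on $\{t=0,\ R\le r\le2R\}$. Then
\[
R^{2+j}\|\D^j\R\|_{(R)}\les\ep_0R^{(j-2)_+-\ga}\quad(j\le3),\qquad R^{1+j}\|\D^j(\psi,\phi)\|_{(R)}\les\ep_0R^{j-3-\ga}\quad(j\le4).
\]
Moreover, on any fixed ball of $T_OM$ and for $\ep_0$ small enough, $\exp_O$ is defined and nonsingular, and $\vartheta,\omega,\R,\psi,\phi,\D\phi$ are $O(\ep_0)$ in $C^3$.
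\end{lemma}

\begin{proof}
Use wave coordinates with unit lapse and zero shift on $\Sigma_0$. On a fixed compact set, Cauchy stability in $H^7$ makes $\g-m$ and $\psi$ of size $O(\ep_0)$ in $C^5$. The last assertion follows from the geodesic equation and \eqref{radial}.

Next rescale a ball of radius $R/2$, centered at distance $R$ from the origin, to unit size. The mass becomes $R$. Let $\pa$ include time derivatives, and put
\[
G_n=\sum_{j\le n}\|\pa^j(\g-m)\|_{L^2},\qquad \mathcal K=\sum_{j\le5}R^{5-j}\|\pa^j\psi\|_{L^2}.
\]
Initially $G_4\les\ep_0R^{-\ga}$ and $G_5+\mathcal K\les\ep_0R^{1-\ga}$. Sobolev's inequality at scale $1/R$ gives $\|(\pa\psi,R\psi)\|_{L^\infty}\les R^{-5/2}\mathcal K$. Hence the matter source $(\pa\psi)^2+R^2\psi^2\g$ has at most $n-1$ derivatives of size $O(R^{n-15/2}\mathcal K^2)$ in $L^2$, for $n=4,5$. While $G_4\le1$, the usual energy inequalities in a truncated backward cone give
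\[
\mathcal K'\les\mathcal K,\qquad G_n'\les G_n+R^{n-15/2}\mathcal K^2 .
\]
The initial bounds therefore persist for a fixed rescaled time. They also hold on Lipschitz graphs of small slope.

By uniqueness these local solutions fit together in a wedge $\{|t|\le c\langle x\rangle\}$. There the Christoffel symbols are $O(\ep_0\langle x\rangle^{-1-\ga})$ and the curvature is $O(\ep_0\langle x\rangle^{-2-\ga})$. Along a geodesic from $O$ tangent to $\Sigma_0$, the velocity and the parallel frame thus change by $O(\ep_0)$. The Jacobi equation gives $d\exp_O=I+O(\ep_0)$. So $\exp_O(\{t=0\})$ is a graph of slope $O(\ep_0)$ inside the wedge. The bounds on $G_4,G_5,\mathcal K$ on this graph are the stated estimates.
\end{proof}

We will use the following standard \emph{continuation principle}. Suppose that $\exp_O$ is defined and nonsingular in a globally hyperbolic star-shaped region. Let $p$ be a point of its future boundary, near which that boundary is uniformly spacelike and $\theta,\theta^{-1}$ are bounded. Suppose that the data induced on small spacelike discs just below $p$ stay bounded in $H^3\times H^2$ as the discs approach $p$. The reduced equations are locally well posed in $H^3\times H^2$, with persistence of smoothness \cite{HKM}. So the development of one of these discs reaches past $p$, and by maximality it lies in $M$. The radial geodesics continue, and $\exp_O$ is defined and nonsingular near $p$.

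\subsection{The exterior region and the main norms}\label{norms}
Let $u=t-r$, $v=t+r$, and
\[
U=2-u,\quad V=2+v,\quad \ell=\sqrt{UV},\quad B=\sqrt{V/U},\quad f=\log(V^2/U).
\]
Define
\[
\EE=\{t\ge0,\ uv^{1-\eta}\le1\},\qquad\EE_T=\EE\cap\{f\le\log T\}.
\]
The sets $\EE_T$ are compact and star-shaped. In $\EE$ we have $u\le1$. The set $\EE$ contains $\{t\ge0,\ uv\le1\}$ and all but a compact part of each hyperboloid $\{uv=\text{const}\}$. Lemma \ref{local} controls $\EE_{100}$. We therefore work on $\EE_T\setminus\EE_{100}$ with $T\ge1000$, where $r\approx v\approx V$.

Let $n_1,n_2$ be orthonormal vectors tangent to the spheres, and let
\[
n_3=2B^{-1}\pa_u,\qquad n_4=2B\pa_v,\qquad X=U\pa_u+V\pa_v=\tfrac\ell2(n_3+n_4).
\]
We write $|F|$ for the Euclidean norm of the components of $F$ in the frame $n_1,\dots,n_4$. For example $|\pa_\mu|\les B$ and $|S|\les\ell$.

Let $\mathcal V=\{U\pa_u,V\pa_v,\Omega_{ij}\}$, where the $\Omega_{ij}$ are the rotations. A function is \emph{regular} if it is bounded together with all its $\mathcal V$-derivatives. Let $|F|_j$ be the sum of the absolute values of the $\mathcal V$-derivatives of order at most $j$ of the components of $F$, in a fixed atlas of $\Sp$. Powers of $U$ and $V$ can be moved through $|\cdot|_j$.

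We denote by $\LL$ a product of $|\LL|$ flat Lie derivatives along the translations $\pa_\mu$ and the Lorentz fields $\Omega_{\mu\nu}$. The number of translations in $\LL$ is $a(\LL)$.

\begin{lemma}\label{fields}
We have $|F|_j\approx\sum_{|\LL|\le j}U^{a(\LL)}|\LL F|$ and $\ell|\pa F|_j\les|F|_{j+1}$. At each point, every vector of norm at most $\ell$ is the value of a flat Killing field $Z$ which is a bounded combination of $U\pa_\mu$ and $\Omega_{\mu\nu}$, with $U$ frozen, and which satisfies $|\pa Z|\les1$ at that point.
\end{lemma}

\begin{proof}
Put $\widehat x_i=x_i/r$ and $\overline\pa_i=\pa_i-\widehat x_i\pa_r$. Then
\[
\pa_t=\pa_u+\pa_v,\qquad\pa_i=\widehat x_i(\pa_v-\pa_u)+\overline\pa_i,\qquad\Omega_{0i}=\widehat x_i(v\pa_v-u\pa_u)+t\overline\pa_i .
\]
So $\{U\pa_\mu,\Omega_{\mu\nu}\}$ and $\mathcal V$ have the same span over the regular functions. The rotations preserve $n_3$ and $n_4$, and
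\[
[\Omega_{0i},\pa_v]=-\widehat x_i\pa_v+\tfrac u{2r}\overline\pa_i,\quad[\Omega_{0i},\pa_u]=\widehat x_i\pa_u-\tfrac v{2r}\overline\pa_i,\quad[\pa_i,\pa_v]=-[\pa_i,\pa_u]=\tfrac1{2r}\overline\pa_i .
\]
Thus $[\Omega_{\mu\nu},n_c]$ and $U[\pa_\mu,n_c]$ have regular components for $c=3,4$. By orthogonality the same holds for $c=1,2$. This proves the first claim.

For the second, each $\ell n_c$ is a regular combination of the fields in $\mathcal V$. The flat derivatives $\ell\pa_{n_c}n_d$ are regular, because $\ell B/r\approx1$. For the third, use $U\pa_\mu$, $B^{-1}\Omega_{ij}$ and $\widehat x^i\Omega_{0i}$, with the coefficients frozen at the point.
\end{proof}

For $u>0$ let $\tau=\sqrt{uv}$, and let $|F|_H$ be the norm in an orthonormal frame containing $S/\tau$. The two frames differ by a boost with factor $v\ell/(V\tau)\gtrsim1$. Hence, for a tensor with $i$ indices,
\begin{equation}\label{boost}
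\tau^i|F|_H\les(v\ell/V)^i|F| ,
\end{equation}
where an antisymmetric pair counts as one index.

In the coordinates $(\log U,\log V,\Theta)$, $\Theta\in\Sp$, the set $\EE_T\setminus\EE_{100}$ is the product of a uniformly Lipschitz planar domain with $\Sp$. We cover it with boundedly overlapping \emph{cells}, each the product of a uniformly Lipschitz set of unit size with $\Sp$. The measure is $d\log U\,d\log V\,d\Theta$. We also use three families of hypersurfaces:
\begin{itemize}
\item the \emph{slices} $\{f=c\}$, with the measure $d\log U\,d\Theta$;
\item the \emph{cones} $\{u=cv\}$, with the measure $d\log v\,d\Theta$;
\item the \emph{hyperboloids} $\{uv=c\}$, $c>0$, with the measure $d\log v\,d\Theta$.
\end{itemize}
Unless the domain is specified, norms are local: they are taken on a cell or on a unit piece of a hypersurface. Let $\|F\|_j$ be the $L^2$ norm of $|F|_j$ on a cell. Let $\|F\|_j^*$ be the sum of $\|F\|_j$ and the supremum of the same norms on nearby unit pieces of slices. The Sobolev inequalities in dimensions four and three give
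\begin{equation}\label{sob}
\|FG\|_j\les\|F\|_3\|G\|_j\ \ (j\le3),\qquad|F|\les\|F\|_2^*,\qquad|F|_1\les(\|F\|_2^*\|F\|_3^*)^{1/2}.
\end{equation}
By the trace theorem, the $L^2L^4_\Theta$ norm of $F$ on any of these hypersurfaces is $\les\|F\|_1$. Its $L^2$ norm is controlled by $F$, $U\pa_uF$ and $V\pa_vF$ alone.

\subsection{The main bootstrap proposition}
We normalize the unknowns by
\[
\GG=(\vartheta,\ell\omega),\qquad\WW=\ell^2\W,\qquad N=\ell(\psi,\phi),\qquad N'=\ell^2(\phi,\D\phi).
\]

\begin{proposition}\label{boot}
Assume that $\exp_O$ is defined and nonsingular on $\EE_T$, and that
\begin{align}
&\big\||\GG|_2\big\|_{L^{2+\eta}(\Sp)}\le\ep_1\quad\text{on all spheres},\label{B1}\\
&\big\||\GG|_3\big\|_{L^2}\le\ep_1V^{1-\ga+\eta}\quad\text{on spheres with $u\le0$ and on hyperboloids},\label{B2}\\
&\|\WW\|_2^*\le\ep_1V^{-\ga+\eta},\qquad\|\WW\|^*_3\le\ep_1V^{1-\ga+\eta},\label{B3}\\
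&\|N\|_2^*\le\ep_1V^{-1+\eta},\qquad\|N\|_3^*\le\ep_1V^{-\ga+4\eta},\qquad\|N'\|_3^*\le\ep_1V^{1-\ga+\eta}.\label{B4}
\end{align}
Then the same bounds hold with $\ep_1$ replaced by $C\ep_0$, where $C$ is independent of $T$.
\end{proposition}

We record some consequences of the hypotheses. By \eqref{B1} and Sobolev's inequality on $\Sp$,
\begin{equation}\label{sphere}
|\GG|_1\les\ep_1,\qquad\big\||\GG|_2F\big\|_{L^2(\Sp)}\les\ep_1\|F\|_{H^1(\Sp)} .
\end{equation}
By the Leibniz rule, $h$ and $\ell\omega(e_a)$ obey the same bounds as $\GG$. We include them in $\GG$, so that \eqref{cov} reads
\begin{equation}\label{Dd}
\ell(\D-\pa)F=\GG*(\ell\pa F,F).
\end{equation}
It follows that $\|N'\|_2^*\les\|N\|_3^*$. Also, \eqref{B2} gives $\|\GG\|_3\les\ep_1V^{1-\ga+\eta}$.

The future boundary of $\EE_T$ is spacelike. Indeed,
\begin{equation}\label{grad}
\D\log(U^pV^{-q})=\ell^{-1}\big(pn_4+qn_3+O(\ep_1)\big),
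\end{equation}
which takes care of the slices. For the remaining part let $\mathfrak n=du/u+(1-\eta)dv/v$. By \eqref{gauss}, $h\cdot\mathfrak n=-\eta\,h\cdot dv/v$. Hence $\g^{-1}(\mathfrak n,\mathfrak n)=(-4+4\eta+O(\ep_1))/(uv)<0$.

\begin{lemma}\label{comm}
Let $|\LL|\le j\in\{2,3\}$. Then $\ell U^{a(\LL)}|[\LL,\D]F|\les C_1+C_2$, where
\[
\|C_1\|_{L^2(\Sp)}\les\ep_1\big\||F|_j\big\|_{L^2(\Sp)},
\]
and $C_2=0$ if $j=2$. If $j=3$, $\|F\|_2^*\les\ep_1V^\kappa$ and $\|F\|_3^*\les\ep_1V^{\kappa+1}$, then $\|C_2\|_0\les\ep_1^2V^{\kappa+1-\ga+2\eta}$.
\end{lemma}

\begin{proof}
The operator $\LL$ commutes with $\pa$ and with contractions. By \eqref{cov} and Lemma \ref{fields}, the commutator is bounded by $\sum_{i=1}^j|\GG|_i|F|_{j+1-i}$. The terms $i=1,2$ form $C_1$ and are bounded by \eqref{sphere}. There remains $C_2=|\GG|_3|F|_1$.

Where $u\le0$, we use \eqref{B2} on each sphere together with
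\[
\big\||F|_1\big\|_{L^\infty(\Sp)}\les\big\||F|_2\big\|_{L^2(\Sp)}^{1-\eta}\big\||F|_3\big\|_{L^2(\Sp)}^\eta .
\]
H\"older's inequality gives the bound $\ep_1^2V^{1-\ga+\eta}V^{\kappa+\eta}$. The part $u>0$ has width $V^{\eta-1}$ in $u$ and is foliated by hyperboloids. There $\||\GG|_3\|_{L^2}\les\ep_1V^{(\eta-1)/2}V^{1-\ga+\eta}$, while $|F|_1\les\ep_1V^{\kappa+1/2}$ by \eqref{sob}. This gives the same bound.
\end{proof}

\section{Improved energy estimates}\label{energy}

\subsection{The linear estimate}
A Weyl field is a tensor $W$ with the algebraic symmetries of $\W$. We use the following properties of its Bel--Robinson tensor $Q$, see \cite[Chapter 7]{CK}. It is symmetric, trace-free, and nonnegative on future causal vectors, and $|\D\cdot Q|\les|W||\D\cdot W|$. With $n_0=X/\ell$,
\[
Q(n_0,n_0,n_0,n_3+n_4)\approx|W|^2,\qquad Q(n_0,n_0,n_0,n_4)\gtrsim|\iota_{n_4}W|^2 .
\]

\begin{lemma}\label{linear}
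Let $w=U^\alpha V^{-\beta}$ with $\alpha>0$ and $\beta>-1$. Let $(\Psi,\mathcal F)$ be either $(\ell^2W,\ \ell^3\D\cdot W)$ for a Weyl field $W$, or $(\ell(\varphi,\Phi),\ \ell^2F)$ for a solution of \eqref{KG}. Put
\[
\mathcal N=\|w\Psi\|_{L^2(\pa_-)}+\|w\mathcal F\|_{L^2(\EE_T\setminus\EE_{100})},
\]
where $\pa_-$ is the past boundary of $\EE_T\setminus\EE_{100}$. If $\ep_1$ is small in terms of $\alpha,\beta$, then the following global $L^2$ norms are $\les\mathcal N$:
\begin{itemize}
\item[(a)] that of $w\Psi$ on $\EE_T\setminus\EE_{100}$ and on every slice;
\item[(b)] in the Weyl case, that of $w\ell\,\iota_SW$ on cones with $u\le0$ and on hyperboloids, and that of $w\tau^2|W|_H$ on hyperboloids;
\item[(c)] in the Klein-Gordon case, that of $w\tau|(\varphi,\Phi)|_H$ on hyperboloids with $\tau\ge1$.
\end{itemize}
\end{lemma}

\begin{proof}
{\bf Step 1.} We construct a symmetric tensor $\T$, nonnegative on future causal vectors, such that
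\begin{equation}\label{div}
\T(X,X)\approx|\Psi|^2,\qquad\D^a(\T_{ab}X^b)\ge-C\ell^{-2}\big(\ep_1|\Psi|^2+|\Psi||\mathcal F|\big).
\end{equation}
Since $X=(2+r)\pa_t+t\pa_r$, the symmetric part of $\pa X$ is $t/r$ times the metric of the spheres. By \eqref{Dd}, $\D X=\pa X+O(\ep_1)$.

In the Weyl case take $\T=Q(\cdot,\cdot,X,X)$. As $Q$ is trace-free, the main term in the divergence is $3(t/r)Q(n_3,n_4,X,X)\ge0$. This gives \eqref{div}.

In the Klein-Gordon case let $z=\pa\log r$, so that $|z|_1\les\ell^{-1}$. Put
\[
\widetilde\Phi=\Phi+\varphi z,\qquad\T=\widetilde\Phi\otimes\widetilde\Phi-\tfrac12(\widetilde\Phi^a\widetilde\Phi_a+\varphi^2)m .
\]
Suppose first that $\D=\pa$ and $F=0$. Since $\pa^az_a=z^az_a$,
\[
\pa^a\widetilde\Phi_a=\varphi+z^a\widetilde\Phi_a,\qquad d\widetilde\Phi=\widetilde\Phi\wedge z,\qquad d\varphi=\widetilde\Phi-\varphi z .
\]
Therefore $\pa^a\T_{ab}=(\widetilde\Phi^a\widetilde\Phi_a+\varphi^2)z_b$. As $z(X)=t/r$, we obtain
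\[
\pa^a(\T_{ab}X^b)=(t/r)\big(\Phi(n_1)^2+\Phi(n_2)^2\big)\ge0 .
\]
In general the same computation produces, in addition, the terms containing $F$, $(\D-\pa)X=O(\ep_1)$ and $(\D-\pa)z=O(\ep_1\ell^{-2})$. This gives \eqref{div}.

{\bf Step 2.} Consider the current $J=w^2V^{-2}\T(X,\cdot)$. By \eqref{grad}, the gradient of the weight is uniformly future timelike. Hence
\[
\D\cdot J\ge w^2V^{-2}\ell^{-2}\big(c|\Psi|^2-C|\mathcal F|^2\big).
\]
We have $dx\approx V^2\ell^2\,d\log U\,d\log V\,d\Theta$. Integrate over the part $\{\chi\le c\}$ of the domain, for $\chi\in\{f,\ uv,\ u/v\}$. The flux through the future boundary of $\EE_T$ is nonnegative. So the integral of $w^2|\Psi|^2$ is $\les\mathcal N^2$, and so is the flux
\[
\int_{\chi=c}w^2V^{-2}\,\T(X,-\D\chi)\,\frac{dx}{d\chi}.
\]
For $\chi=f$ this gives (a), by \eqref{grad}.

By \eqref{gauss}, $-\D(uv)=2S$, and for $u\le0$
\[
-v^2\D(u/v)=2v\pa_v+2|u|\pa_u+O(\ep_1|u|B).
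\]
In both cases the flux is comparable to $\int w^2\T(X,\mathfrak m)\,d\log v\,d\Theta$, where $\mathfrak m=(v/B)n_4+|u|Bn_3$. For the cones the error is absorbed, since $|u|B\le v/B$. In the Weyl case
\[
\T(X,\mathfrak m)\gtrsim\ell^3\big((v/B)|\iota_{n_4}W|^2+|u|B|W|^2\big)\gtrsim\ell^2|\iota_SW|^2 .
\]
For $u>0$ the vector $X-S=2\pa_v+2(1-u)\pa_u$ is future causal. Hence $\T(X,S)$ dominates $Q(S,S,S,S)\approx\tau^4|W|_H^2$ in the Weyl case, and $\T(S,S)\approx\tau^2|(\varphi,\widetilde\Phi)|^2_H$ in the Klein-Gordon case. Finally $|z|_H\les1/\tau$ by \eqref{boost}. This proves (b) and (c).
\end{proof}

\subsection{Proof of the bounds on the fields}
We commute the equations with all $\LL$ of order at most $j$. We apply Lemma \ref{linear} with the weights $U^{a(\LL)}w_\kappa$, where
\[
w_\kappa=U^{\eta/2}V^{-\kappa-\eta},\qquad\kappa\ge-1,
\]
and sum over $\LL$. The terms $C_1$ of Lemma \ref{comm} are absorbed by the left-hand side of (a). Suppose that the data and the remaining sources are locally $O(\ep_0V^\kappa)$. Since $U\le V$, their weighted squares are summable over the cells. Then all the norms in Lemma \ref{linear}, taken without the weight $w_\kappa$, are locally $O(\ep_0V^{\kappa+\eta})$.

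On $\{t=0\}$, \eqref{sphere} and \eqref{Dd} allow us to replace $\pa^i$ by $\D^i$ for $i\le3$. So the data are bounded by Lemma \ref{local}, which also controls the slice $\{f=\log100\}$. We use $\ep_1^2\le\ep_0$ throughout.

\medskip
{\bf Step 1: the field $N$.} For $j=2$ there is no other source, and the data allow $\kappa=-1$. For $j=3$ the data are $O(\ep_0V^{-\ga})$ and $\|C_2\|_0\les\ep_1^2V^{-\ga+3\eta}$, so we take $\kappa=-\ga+3\eta$. This improves the first two bounds in \eqref{B4}.

\medskip
{\bf Step 2: the field $N'$.} Let $(\xi_c,\xi'_{ac})=\LL(\phi_c,\D_a\phi_c)$ with $|\LL|\le3$. The tensor $\xi'$ is symmetric. The pair solves the covector-valued system \eqref{KG} with a source $\mathbf F$, and
\[
\ell^3U^{a(\LL)}|\mathbf F|\les C_1+C_2+|\ell^2\R*N|_3 .
\]
Here $\|C_2\|_0\les\ep_1^2V^{1-2\ga+6\eta}$ by Lemma \ref{comm}, and $\|\ell^2\R*N\|_3\les\ep_1^2V^{1-2\ga+5\eta}$ by \eqref{sob}. The data are $O(\ep_0V^{1-\ga})$. We take $\kappa=1-\ga$.

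To reduce to scalar systems, let $Z$ be one of $\pa_\mu$, $\Omega_{ij}$, $X$, and let $\la_Z$ be $U$, $B^{-1}$, $1$ respectively. Put
\[
\varphi^Z=Z^c\xi_c,\qquad\Phi^Z_a=Z^c\xi'_{ac}+\pa_aZ^c\,\xi_c,\qquad\Psi^Z=\ell\la_Z(\varphi^Z,\Phi^Z).
\]
We have $\la_Z|\pa^iZ|\les\ell^{1-i}$ for $i\le2$. The vectors $\la_ZZ/\ell$ span the tangent space uniformly, and the rotations span the tangent plane of the sphere. Hence
\[
\ell^2|(\xi,\xi')|\les\sum_Z|\Psi^Z|+\ell|\xi|,\qquad\ell^2\sum_{A=1,2}|\xi'(\cdot,n_A)|\les\sum_{i,j}|\Psi^{\Omega_{ij}}|+\ell|\xi| .
\]
When $\D=\pa$ and $\mathbf F=0$, the pair $(\varphi^Z,\Phi^Z)$ solves \eqref{KG} with
\[
F^1=F^2=0,\qquad F^3=2\pa^aZ^c\xi'_{ac}+\square Z^c\xi_c .
\]
This source vanishes for the Killing fields. For $Z=X$ it involves only $\xi$ and the components $\xi'(n_A,n_A)$. In general, by \eqref{Dd},
\[
\ell^2\la_Z|F|\les\ell^3|\mathbf F|+\ep_1\ell^2|(\xi,\xi')|+\mathbf 1_{Z=X}\Big(\sum_{i,j}|\Psi^{\Omega_{ij}}|+\ell|\xi|\Big).
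\]
Apply Lemma \ref{linear} with the weights $U^{a(\LL)}\la_Zw_\kappa$. Add the estimates, multiplying those for $Z=X$ by a small constant. The term $\ell U^{a(\LL)}|\xi|\les|N|_3$ was bounded in Step 1. This improves the last bound in \eqref{B4}.

\medskip
{\bf Step 3: the Weyl tensor.} Each $\LL\W$ is a Weyl field, and $\ell^3\D\PP=N*N'$. By \eqref{sob},
\begin{equation}\label{source}
\|N*N'\|_2\les\ep_1^2V^{-2\ga+8\eta},\qquad\|N*N'\|_3\les\ep_1^2V^{1-2\ga+5\eta}.
\end{equation}
For $j=3$ we also have $\|C_2\|_0\les\ep_1^2V^{1-2\ga+3\eta}$. So we may take $\kappa=j-2-\ga$ for $j=2,3$. This improves \eqref{B3}.

\section{Improved bounds on the frame}\label{frame}

We now improve \eqref{B1} and \eqref{B2}. Let $\YY=\ell\,\iota_S\R$, so that $\ell Y=\YY*(1+\vartheta)$. By Section \ref{energy} and \eqref{sob},
\begin{equation}\label{Y0}
|\YY|\les\ep_0V^{-\ga+\eta},\qquad\|\YY\|_3\les\ep_0V^{1-\ga+\eta}.
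\end{equation}

{\bf Step 1.} We claim that on cones with $u\le0$ and on hyperboloids,
\begin{equation}\label{Y1}
\big\||\YY|_j\big\|_{L^2}\les\ep_0V^{j-2-\ga+\eta},\qquad j=2,3 .
\end{equation}
For the Weyl part, $\LL(\iota_S\W)$ equals $\iota_S\LL\W$ plus terms with fewer derivatives of $\W$. The first term is bounded by Lemma \ref{linear}(b), and the others by the trace theorem.

The Ricci part is bounded by $|\ell^2\PP|_j$, where $\ell^2\PP=N*N$. For $j=2$ we take the trace of $\|N*N\|_3\les\ep_1^2V^{-2\ga+8\eta}$. For $j=3$ it suffices to bound $\|\ell^3\pa\PP\|_3$, since the $L^2$ trace needs only $U\pa_u$ and $V\pa_v$. By \eqref{Dd}, \eqref{sphere} and \eqref{source},
\[
\|\ell^3\pa\PP\|_3\les\ep_1^2V^{1-\ga}+\ep_1\|\ell^3\pa\PP\|_3+\|\GG\|_3\sup|\ell^2\PP|_1 .
\]
As $|\ell^2\PP|_1\les|N||N|_1\les\ep_1^2V^{-1}$, this proves \eqref{Y1}.

\medskip
{\bf Step 2.} We claim that on every cone, including the timelike ones,
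\begin{equation}\label{Y2}
\big\||\YY|_2\big\|_{L^2L^{2+\eta}_\Theta}\les\ep_0V^{-\ga+3\eta}.
\end{equation}
For $u>0$ we integrate in $u$ from the light cone. With norms in $L^2(\Sp)$,
\[
\big\||\YY|_2\big\|^2(u,v)\les\big\||\YY|_2\big\|^2(0,v)+\int_0^{u}\big\||\YY|_2\big\|\,\big\||\YY|_3\big\|\,du' .
\]
Here $u\le v^{\eta-1}$. Integrating over $v\approx V$ and using \eqref{Y1} on the hyperboloids, we find that the $L^2$ norm of $|\YY|_2$ on any cone is $\les\ep_0V^{-\ga+3\eta/2}$. Its $L^2L^4_\Theta$ norm is $\les\ep_0V^{1-\ga+\eta}$, by \eqref{Y0} and the trace theorem. Interpolation gives \eqref{Y2}.

The bounds \eqref{Y1} and \eqref{Y2} also hold for $\ell Y$. Indeed, by the Leibniz rule the only new terms are $|\YY||\vartheta|_2$, $|\YY|_1|\vartheta|_2$ and $|\YY||\vartheta|_3$. They are controlled by \eqref{Y0}, \eqref{sphere}, \eqref{B1} and \eqref{B2}.

\medskip
{\bf Step 3.} We prove the pointwise inequality
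\begin{equation}\label{hardy}
|\GG|_j(x)\les\ep_0+\int_{\{\la\le1:\ \la x\notin\EE_{100}\}}|\ell Y|_j(\la x)\,\frac{d\la}\la,\qquad j\le3,
\end{equation}
for $\GG=(\vartheta,\ell\omega)$. Let $y=\la x$ and $b=B(x)/B(y)\ge1$. The frames at the two points are related by $n_4(x)=bn_4(y)$ and $n_3(x)=b^{-1}n_3(y)$. Moreover
\[
\frac{b\,\ell(x)}{\ell(y)}=\frac{V(x)}{V(y)}\le\frac1\la .
\]
The vectors $S/\ell,n_3,n_1,n_2$ form a frame at $x$, which is related to $n_1,\dots,n_4$ by a regular matrix with regular inverse.

Since $Y(S)=0$, the form index of $\omega$ in \eqref{radial} only takes the values $n_3,n_1,n_2$. It therefore contributes no positive power of $b$. The antisymmetric pair of indices contributes at most one factor $b$. So the integrand for $\ell\omega$ is $\les|\ell Y|(y)/\la$.

The integrand for $\vartheta$ is $\la^{-1}(1-\la)Y(y)S(y)$. It vanishes on $S$ in both of its indices, so no positive power of $b$ occurs. As $|S|\les\ell$, it obeys the same bound.

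These bounds survive differentiation. The $\mathcal V$-derivatives of $b$ are $O(b)$. The dilation preserves the rotations, and multiplies $U\pa_u$ and $V\pa_v$ by the regular factors $\la U(x)/U(y)\le1$ and $\la V(x)/V(y)\le1$. Finally, for $y\in\EE_{100}$ the fields in $\mathcal V$ become $O(|y|)\pa_y$. By Lemma \ref{local}, the components of $Y(y)$ and these derivatives of them are $O(\ep_0|y|)$, which is integrable against $d\la/\la$. This proves \eqref{hardy}.

\medskip
{\bf Step 4.} As $\la$ varies, the dilates of a sphere sweep out a cone. Apply Minkowski's inequality to \eqref{hardy}, and the Cauchy--Schwarz inequality on dyadic intervals of $\la$. By \eqref{Y2}, the left-hand side of \eqref{B1} is
\[
\les\ep_0\sum_{n\ge0}2^{(-\ga+3\eta)n}\les\ep_0 .
\]
In the same way, \eqref{Y1} with $j=3$ improves \eqref{B2} on spheres with $u\le0$. Dilations map hyperboloids to hyperboloids and preserve $d\log v\,d\Theta$. So \eqref{Y1} and Minkowski's inequality improve \eqref{B2} on hyperboloids as well. This completes the proof of Proposition \ref{boot}.

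\begin{corollary}\label{ext}
The map $\exp_O$ is defined and nonsingular on $\EE$. There the bounds \eqref{B1}--\eqref{B4}, and the flux bounds of Section \ref{energy}, hold with constant $C\ep_0$.
\end{corollary}

\begin{proof}
The hypotheses of Proposition \ref{boot} hold for $T=1000$ by Lemma \ref{local}. Suppose that they hold for all $T<T_*<\infty$. In the rest of the proof constants may depend on $T_*$.

By \eqref{sob} and \eqref{sphere}, the unknowns $\mathbf u=(\W,\psi,\phi,\D\phi)$ and $\mathbf v=(\theta,\omega)$ are bounded in $C^1$. Differentiate \eqref{radial} $n$ times. The contribution of small $\la$ is bounded, since the solution is smooth near $O$. Moser's inequality and Gronwall's lemma in $\la$ give
\[
\|\mathbf v\|_{H^n(\EE_T)}\les_n1+\|\mathbf u\|_{H^n(\EE_T)} .
\]
By \eqref{bianchi} and \eqref{KG}, $\mathbf u$ solves a symmetric hyperbolic system. Its coefficients are smooth functions of $\mathbf v$, and its right-hand side is polynomial in $\mathbf u$. The energy inequality for $\pa^n\mathbf u$ and Moser's inequality give
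\[
\frac d{dT}\|\mathbf u\|^2_{H^n(\EE_T)}\les_n1+\|\mathbf u\|^2_{H^n(\EE_T)} .
\]
Thus the solution is smooth up to the boundary of $\EE_{T_*}$. By the continuation principle $\exp_O$ extends beyond $\EE_{T_*}$. By Proposition \ref{boot} and continuity, the hypotheses then hold for some $T>T_*$.
\end{proof}

\section{The interior region}\label{interior}

\subsection{The equations and the norms}
Inside the future light cone write $x=\tau y$ with $y\in\mathbb H^3$, and let $s=\log\tau$. By \eqref{gauss}, $\g=-d\tau^2+\tau^2\wg$. Put $K=\frac12\pa_s\wg$. In this section $\nabla$, volumes and the norms of tangential tensors refer to $\wg$. The distance $d$ and balls refer to the fixed hyperbolic metric $g_{\mathbb H}$, whose origin is $o$. Thus $v=\tau e^{d(o,y)}$.

We decompose $\tau^2\R$, in orthonormal frames containing $\pa_\tau$, into tangential tensors $\sR$. Let $\sW=(\mathsf E,\mathsf H)$ be the electric and magnetic parts of $\tau^2\W$, and let $\mathsf r=\tau^2\R_{\tau\tau}$. Let $D_s$ differentiate components in frames that are parallel along the rays. The Riccati, Codazzi and Gauss equations are
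\begin{gather}
D_sK+K+K^2=-\sR_{i0j0},\qquad\pa_s\tr K+\tr K=-|K|^2-\mathsf r,\label{ric}\\
\nabla_iK_{jl}-\nabla_jK_{il}=1*\sR,\qquad\mathrm{Riem}(\wg)=R_{-1}+1*\sR+1*K+K*K,\label{cod}
\end{gather}
where $R_{-1}$ is the parallel tensor of constant curvature $-1$. Also $[D_s,\nabla]F=K*\nabla F+\nabla K*F$.

For the scalar field put $A=(A_1,A_2,A_3)$, where $A_1=\tau^{3/2}\psi$, $A_2=\pa_\tau A_1$ and $A_3=\tau^{-1}\nabla A_1$. Then
\begin{equation}\label{Aeq}
\begin{split}
&\pa_sA_1=\tau A_2,\qquad D_sA_3=\nabla A_2-A_3+K*A_3,\\
&\pa_sA_2=-\tau A_1+\operatorname{div}A_3+\tfrac3{4\tau}A_1-\tr K\,\big(A_2-\tfrac3{2\tau}A_1\big).
\end{split}
\end{equation}
The evolution part of \eqref{bianchi} is, see \cite[Section 7.2]{CK},
\begin{equation}\label{Weq}
D_s\mathsf E+\mathsf E-\operatorname{curl}\mathsf H=K*\sW+\mathsf J,\qquad D_s\mathsf H+\mathsf H+\operatorname{curl}\mathsf E=K*\sW+\mathsf J .
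\end{equation}
Here $\mathsf J$ stands for the symmetric trace-free parts of $\tau^3J_{i0j}$ and $\tau^3J^*_{i0j}$, where $J_{bcd}$ is the right-hand side of \eqref{bianchi} and $J^*$ is its dual in $c,d$.

The multiple of $m$ in $\PP$ contributes only pure trace or antisymmetric terms, so it drops out of $\mathsf J$. What remains is $\frac12(\phi_d\D_b\phi_c-\phi_c\D_b\phi_d)$ with $b$ tangential. A tangential derivative gains a factor $\tau^{-1}$. Hence for $\tau\ge1$
\begin{equation}\label{J}
\mathsf J=\tau^{-1}A*(\nabla A+A+K*A),\qquad\sR=1*\sW+\tau^{-1}A*A,\qquad\mathsf r=\tau^{-1}A*A .
\end{equation}

We use the norms
\[
\|F\|_{j,\sigma}=\sup_{y\in\mathbb H^3}\sum_{i\le j}\big\|e^{-\sigma d(\cdot,y)}\nabla^iF\big\|_{L^2},
\]
with the two exponents
\[
\sigma_1=1-\ga+\delta/2,\qquad\sigma_2=\delta/2 .
\]
These norms dominate $\|F\|_{H^j_{ul}}$. As long as $\wg\approx g_{\mathbb H}$, the Sobolev inequalities hold uniformly on unit balls. For tensors this follows from the scalar case and $|\nabla|F||\le|\nabla F|$.

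\subsection{Some lemmas}

\begin{lemma}\label{Klem}
Let $\mathcal B$ be a ball of radius $2$ and $\mathcal B'$ the concentric unit ball. Assume $|K|+|\wg-g_{\mathbb H}|\les\ep_1$ on $\mathcal B$ up to the time $s$. Put
\[
\rho_1=\|\sR\|_{H^1(\mathcal B)},\qquad\rho_2=\rho_1+\|\mathsf r\|_{H^2(\mathcal B)},\qquad\mathcal I\rho=\int_{-\infty}^se^{-\frac34(s-s')}\rho(s')\,ds' .
\]
Then $\|K\|_{H^1(\mathcal B)}\les\mathcal I\rho_1$ and $\|K\|_{H^2(\mathcal B')}\les\rho_2+\mathcal I\rho_2$.
\end{lemma}

\begin{proof}
Let $\chi$ be a fixed cutoff supported in $\mathcal B$ and equal to $1$ on $\mathcal B'$. Put
\[
y_1=\|K\|_{H^1(\mathcal B)},\qquad y_2=\|\chi^2\nabla^2\tr K\|_{L^2},\qquad y_3=\|\chi^2\nabla^2K\|_{L^2} .
\]
These tend to $0$ as $s\to-\infty$, since the metric is smooth at $O$. By \eqref{ric}, $y_1'+(1-C\ep_1)y_1\les\rho_1$. This gives the first bound.

One integration by parts gives $\|\chi\nabla K\|_{L^4}^2\les\|K\|_{L^\infty}(y_3+y_1)$. By \eqref{cod}, the curl and the divergence of $\nabla K$, taken in the indices of $K$, are bounded by
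\[
|\nabla\sR|+|\nabla^2\tr K|+(1+|\sR|)|K| .
\]
The div--curl identity with the weight $\chi^4$ therefore yields
\[
y_3^2\les y_1^2+y_2^2+\rho_1^2+\rho_1\|\chi\nabla K\|_{L^4}^2 .
\]
Hence $y_3\les y_1+y_2+\rho_1$. Differentiating the trace equation in \eqref{ric} twice gives
\[
y_2'+y_2\les\ep_1(y_1+y_3)+\rho_2\les\ep_1(y_1+y_2)+\rho_2 .
\]
Adding the inequality for $y_1$ and integrating proves the second bound.
\end{proof}

\begin{lemma}\label{data}
For $\tau\le1$ we have $|K|+|\wg-g_{\mathbb H}|+\rho_2\les\ep_0$, uniformly in $\mathcal B$. At $\tau=1$,
\[
\|\sW\|_{1,\sigma_1}+\|A\|_{2,\sigma_2}\les\ep_0 .
\]
For each $\tau_0$, the contribution of $\{v\ge v_0\}$ to these two norms and to $\sup|K|$ tends to $0$ as $v_0\to\infty$, uniformly for $1\le\tau\le\tau_0$.
\end{lemma}

\begin{proof}
We work in $\EE$ with $u>0$, so $U\approx1$. A fixed bounded set is handled by Lemma \ref{local} and \eqref{boost}. Constants for $\tau>1$ may depend on $\tau_0$. The norms $|F|$ and $|F|_j$ of spacetime tensors are those of subsection \ref{norms}.

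{\bf Step 1.} By \eqref{boost} and Corollary \ref{ext}, $|\sR|\les\ep_0\min(v^2,v^{-\ga+\eta})$. By \eqref{ric}, $K$ obeys the same bound. Integrating $\pa_s\wg=2K$ gives $|\wg-g_{\mathbb H}|\les\ep_0$.

By \eqref{boost}, the vectors $\tau\widehat e$, with $\widehat e$ in an orthonormal frame containing $S/\tau$, have norm $\les\ell$. The last claim of Lemma \ref{fields}, together with \eqref{Dd}, then gives
\begin{equation}\label{convert}
\tau^3|\D\W|_H\les\sum_{|\LL|=1}\tau^2|\LL\W|_H+|\WW|,\qquad\tau^3|\D^2\phi|_H\les\sum_{|\LL|\le2}\tau|\LL\phi|_H+|N|_1 .
\end{equation}
The norm $|\cdot|_H$ is rotation invariant. So Lemma \ref{linear}(b), for $j=2$ and $j=3$, and Sobolev's inequality on the spheres bound the first quantity in $L^2L^\infty_\Theta$ by $\ep_0V^{-\ga+2\eta}$. For the Ricci part, \eqref{sob} and \eqref{B4} give the pointwise bound
\[
\sum_{i\le2}\tau^{2+i}|\D^i\PP|_H\les|N|^2+|N||N'|_1+|N'|^2\les\ep_0^2V^{-\ga+2\eta}.
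\]
Now $\nabla\sR=\tau^3\D\R+(1+K)*\sR$, so $\rho_1\les\ep_0V^{-\ga+2\eta}$. By Lemma \ref{Klem}, $\nabla K$ is $O(\ep_0)$ in $L^2$ on unit balls. The only term of $\nabla^2\mathsf r$ that is not pointwise $O(\ep_0)$ is $\nabla K*\tau^2\PP$. Hence $\rho_2\les\ep_0$.

{\bf Step 2.} Suppose that the $L^2$ norm of $F$ on each unit ball centered at $z$ is at most $e^{-\nu d(o,z)}$, and that $\sigma+\nu>1$. Then $\|F\|_{0,\sigma}\les1$, with uniformly small tails. This follows from H\"older's inequality, because $e^{-2(\sigma+\nu)d(\cdot,y)}$ is integrable on $\mathbb H^3$. We apply this to $\sW$ and $\nabla\sW$, with $\nu=\ga-2\eta$ and $\sigma=\sigma_1$.

{\bf Step 3.} By \eqref{convert}, for $1\le\tau\le\tau_0$,
\[
\sum_{i\le2}|\nabla^iA|\les\sum_{|\LL|\le2}|\LL(\psi,\phi)|_H+|N|_1+|\nabla K||N| .
\]
The last term is covered by Step 2, with $\nu=1-\eta$ and $\sigma=\sigma_2$. Let $F$ be one of the other terms. By Lemma \ref{linear}(c) and the trace theorem, on a unit piece of the hyperboloid,
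\[
\|F\|_{L^2}\les\ep_0V^{-1+\eta},\qquad\|\Omega_{ij}F\|_{L^2}\les\ep_0V^{-\ga+4\eta}.
\]
Let $\zeta=\sigma_2/2$ and $2/q=1-\zeta$. The Gagliardo--Nirenberg inequality on $\Sp$ gives
\[
\|F\|_{L^2L^q_\Theta}\les\ep_0V^{-1+\zeta-\ga\zeta+2\eta} .
\]
The spheres centered at $o$ have area element $\approx V^2d\Theta$. On each of them $e^{-2\sigma_2d(\cdot,y)}$ is bounded in $L^{1/\zeta}$, uniformly in $y$, because $e^{-4d(\cdot,y)}$ is integrable on $\mathbb H^3$. By H\"older's inequality, this piece contributes
\[
\les\ep_0V^{2/q}V^{-1+\zeta-\ga\zeta+2\eta}=\ep_0V^{-23\eta}
\]
to $\|F\|_{0,\sigma_2}$. Summation over dyadic $V$ completes the proof.
\end{proof}

\subsection{Improved control}

\begin{proposition}\label{int}
The map $\exp_O$ is defined and nonsingular in $\{\tau\ge1\}$, and there
\begin{equation}\label{intb}
\|K\|_{H^2_{ul}}+\|\sW\|_{1,\sigma_1}\les\ep_0\tau^{-\ga+\delta},\qquad\|A\|_{2,\sigma_2}\les\ep_0\tau^\delta .
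\end{equation}
\end{proposition}

\begin{proof}
{\bf Step 1.} Assume that for $1\le\tau\le\tau_0$ the map is defined and nonsingular, and
\begin{equation}\label{inta}
\sup|K|+\|\sW\|_{1,\sigma_1}\le\ep_1\tau^{-\ga+\delta},\qquad\|A\|_{2,\sigma_2}\le\ep_1\tau^\delta .
\end{equation}
Then $|\wg-g_{\mathbb H}|\les\ep_1$. By \eqref{J}, $\rho_2\les\ep_1\tau^{-\ga+\delta}$. By Lemmas \ref{Klem} and \ref{data} and by \eqref{cod},
\begin{equation}\label{coef}
\|K\|_{H^2_{ul}}+\|\mathrm{Riem}(\wg)-R_{-1}\|_{H^1_{ul}}\les\ep_1 .
\end{equation}

Fix $y\in\mathbb H^3$ and a small constant $\mu>0$. Put
\[
E_W^2=\sum_{i\le1}\mu^{2i}\int e^{-2\sigma_1d(\cdot,y)}|\nabla^i\sW|^2,\qquad E_A^2=\sum_{i\le2}\mu^{2i}\int e^{-2\sigma_2d(\cdot,y)}|\nabla^iA|^2 .
\]
Commute \eqref{Weq} and \eqref{Aeq} with $\nabla^i$, and pair with $\nabla^i\sW$ and $\nabla^iA$. The terms $\tau A_2$ and $-\tau A_1$ cancel exactly. The principal terms are divergences of vectors of length at most $\frac12|\nabla^i\sW|^2$ and $\frac12|\nabla^iA|^2$. Since $|\nabla d|\le1+C\ep_1$, they contribute at most $(\sigma_1+C\ep_1)E_W^2$ and $(\sigma_2+C\ep_1)E_A^2$ to $\frac12\pa_sE_W^2$ and $\frac12\pa_sE_A^2$. The integrations by parts are justified by cutoffs, since the norms are finite.

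The commutators have the form $\nabla^i(K*F)$ and $\nabla^{i-1}(\mathrm{Riem}(\wg)*F)$, with $F=\sW$ or $F=A$. The part $R_{-1}$ lowers the order by one, so it contributes at most $C\mu$ times the energy. The other parts contribute at most $C_\mu\ep_1$ times the energy. This follows from \eqref{coef} and the product rules on unit balls: $H^2\cdot H^i\subset H^i$ for $i\le2$, and $H^1\cdot H^1\subset L^2$.

Finally, \eqref{J} and $\sigma_2\le\sigma_1$ give $\|\mathsf J\|_{1,\sigma_1}\les\tau^{-1}\|A\|_{2,\sigma_2}^2$. Therefore
\begin{align*}
\pa_sE_W&\le(\sigma_1-1+C\mu+C_\mu\ep_1)E_W+C\ep_1^2\tau^{-1+2\delta},\\
\pa_sE_A&\le(\sigma_2+C\mu+C_\mu\ep_1+C\tau^{-1})E_A .
\end{align*}
Choose $\mu$, and then $\ep_1$, so that $C\mu+C_\mu\ep_1\le\delta/4$. Integrate using Lemma \ref{data}, and take the supremum over $y$. This gives the bounds for $\sW$ and $A$ in \eqref{intb}. Then $\rho_2\les\ep_0\tau^{-\ga+\delta}$, and Lemma \ref{Klem} gives the bound for $K$. In particular \eqref{inta} is improved.

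{\bf Step 2.} Outside a compact set, each slab $\{1\le\tau\le\tau_0\}$ lies in $\EE$. By Lemma \ref{data}, the norms in \eqref{inta} are finite and continuous in $\tau$ as long as the solution exists, and \eqref{inta} holds initially.

It remains to continue the solution past a finite time, on a compact subset of $\mathbb H^3$. In fixed coordinates the Christoffel symbols of $\wg$ have $s$-derivative $1*\nabla K$. So \eqref{intb} keeps $\wg$ bounded in $H^2_{loc}\subset C^{1/2}$. Harmonic coordinates therefore exist on balls of fixed size. Since the Ricci tensor of $\wg$ is bounded in $H^1$, elliptic regularity bounds $\wg$ in $H^3$ in these coordinates. By \eqref{intb}, the data on the hyperboloids are then bounded in $H^3\times H^2$. The coframe and its inverse are bounded, because $\wg\approx g_{\mathbb H}$. The continuation principle applies, and so $\tau_0$ can be taken arbitrarily large.
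\end{proof}

\section{Proof of the main theorem}\label{final}

By Corollary \ref{ext}, Proposition \ref{int} and time reversal, $\exp_O$ is defined and nonsingular on all of $T_OM$. The bounds (ii) follow from \eqref{B3}, \eqref{B4} and \eqref{sob}. The bounds (iii) follow from \eqref{intb} and \eqref{J}.

We show that $(\mathbb R^4,\exp_O^*\g)$ is future causally complete. Let $c(\la)$ be a future causal geodesic. Suppose first that it reaches $\{\tau\ge1\}$. It then stays there, and with $c=(\tau,y)$,
\[
\ddot\tau=-\tau(\wg+K)(\dot y,\dot y)\le0,\qquad|\dot y|\le\dot\tau/\tau .
\]
So on bounded intervals of $\la$ the geodesic stays in a compact set with bounded velocity, and it is complete.

Otherwise $c$ stays in $\EE$, where $f$ is a time function with compact sublevel sets. Outside $\EE_{100}$ put $E=-\g(X,\dot c)$. Then $E\approx\ell|\dot c|$ and $\dot f\approx|\dot c|/\ell$. The symmetric part of $\D X$ is nonnegative up to $O(\ep_0)$, so
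\[
\dot E\le C\ep_0|\dot c|^2\le C\ep_0E\dot f .
\]
Thus $E\les_ce^{C\ep_0f}$. Since $\ell^2\ge e^{f/2}$, the derivative $\dot f\approx E/\ell^2$ is bounded, and $c$ is complete. Past completeness is symmetric.

Every past inextendible causal curve in $\{t\ge0\}$ reaches $\{t=0\}$. Indeed, it leaves $\{\tau>1\}$ because $\wg\approx g_{\mathbb H}$, and after that it stays in a compact set $\EE_T$. So $(\mathbb R^4,\exp_O^*\g)$ is a globally hyperbolic development of the Cauchy hypersurface of Lemma \ref{local}. A causally complete development has no proper extension, so it is the maximal one. The resulting isometry onto $M$ agrees with $\exp_O$ to first order at the origin, and hence everywhere. This proves (i) and completes the proof of Theorem \ref{Main}. \qed

\end{document}
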